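\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\demo}{\vskip0.1cm \noindent {\it Proof. }}
\newcommand{\demodel}[1]{\vskip0.1cm \noindent {\it Proof of #1. }}
\renewcommand{\qed}{\hfill$\Box$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\ext}{E}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\numberwithin{equation}{section}

\title[The Simons cone and the fractional perimeter]{\bf The Simons cone minimizes the fractional perimeter in dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Simons cone in $\R^8$ minimizes the fractional perimeter of order $\alpha$ for every $0<\alpha<1$. Hence singular minimizing nonlocal cones exist in every dimension $N\ge8$. This range of dimensions is optimal when $\alpha$ is close to $1$.
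\end{abstract}

\maketitle

\section{Introduction}

The regularity of area minimizing hypersurfaces is decided by the set
$$
\cO=\{x=(x',x'')\in\R^4\times\R^4\,:\,Q(x)>0\},\qquad Q(x)=|x'|^2-|x''|^2,
$$
whose boundary is the Simons cone. Minimizing cones in $\R^N$ are flat for $N\le7$, see~\cite{Simons}, while $\cO$ minimizes the perimeter, see~\cite{BDG} and the short proof in~\cite{DPP}. This paper concerns the nonlocal counterpart of the second statement.

For $0<\alpha<1$, the fractional perimeter of $E\subset\R^N$ in a bounded open set $\Omega$ is
$$
P_\alpha(E;\Omega)=\frac12\iint_{\R^{2N}\setminus(\Omega^c)^2}\frac{|\chi_E(x)-\chi_E(z)|}{|x-z|^{N+\alpha}}\,dxdz.
$$
We call $E$ \emph{$\alpha$-minimizing} if $P_\alpha(E;\Omega)\le P_\alpha(F;\Omega)$ for every such $\Omega$ and every measurable $F$ with $F\triangle E\subset\Omega$. These sets were introduced in~\cite{CRS}. Since $P_\alpha$ is the quadratic form of $(-\Delta)^{\alpha/2}$ evaluated on characteristic functions, the $\alpha$-harmonic extension of~\cite{CS} turns the problem into a weighted local one. In this way the study of singular points is reduced in~\cite{CRS} to that of $\alpha$-minimizing cones.

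Such cones are flat if $N=2$, see~\cite{SV}. If $\alpha$ is close to $1$ they are flat for $N\le7$, and for larger $N$ the singular set of a minimizer has dimension at most $N-8$, see~\cite{CV}. As to examples, the nonlocal Lawson cones are constructed in~\cite{DPW}, where it is shown that for small $\alpha$ they are unstable if $N\le6$ and stable if $N=7$. The Simons cone in $\R^{2n}$ is stationary by symmetry, and it is stable for every $\alpha$ if $2n\ge14$, see~\cite{FS}. These results concern only the second variation. To our knowledge, it has remained open whether a singular $\alpha$-minimizing cone exists, for any $\alpha$ and in any dimension. See~\cite{Serra} for a survey of the field.

Our main result answers this question. We write points of $\R^N$, $N\ge8$, as $(x,\tilde x)\in\R^8\times\R^{N-8}$, and put $\cO_N=\cO\times\R^{N-8}$.

\begin{thm}\label{thm:main}
For every $0<\alpha<1$ and $N\ge8$ the cone $\cO_N$ is $\alpha$-minimizing.
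\end{thm}

Moreover, it is the only minimizer with its exterior datum.

\begin{thm}\label{thm:remainder}
There exists $C=C(\alpha,N)>0$ such that, if $\Omega$ is a bounded open set and $F\triangle\cO_N\subset\Omega$, then
$$
P_\alpha(F;\Omega)-P_\alpha(\cO_N;\Omega)\ge C\int_{F\triangle\cO_N}\frac{|Q(x)|}{|x|^{2+\alpha}}\,dxd\tilde x.
$$
\end{thm}

The singular set of $\cO_N$ is $\{0\}\times\R^{N-8}$, so we obtain the following.

\begin{corol}
Singular $\alpha$-minimizing cones exist for all $0<\alpha<1$ and $N\ge8$. For $\alpha$ close to $1$, the bounds $N\le7$ and $N-8$ in~\cite{CV} are optimal.
\end{corol}

In the local formulation the result is a trace inequality. The notation is recalled in Section~\ref{sect:prelim}.

\begin{thm}\label{thm:local}
Let $u=\chi_{\cO_N}-\chi_{\cO_N^c}$ and $w=\ext_\alpha(u)$. If $\phi\in X^\alpha(\R^{N+1}_+)$ has bounded support and $u+\tr(\phi)=\chi_F-\chi_{F^c}$, then
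$$
\int_{\R^{N+1}_+}y^{1-\alpha}\big(|\nabla(w+\phi)|^2-|\nabla w|^2\big)\ge C\int_{F\triangle\cO_N}\frac{|Q(x)|}{|x|^{2+\alpha}}\,dxd\tilde x,
$$
with $C=C(\alpha,N)>0$.
\end{thm}

The plan of the proof resembles that in the work of Br\"andle, Colorado and de Pablo~\cite{BCP} on concave-convex problems. There a nonlocal quantity is rewritten on a weighted half-space, variables are separated so that a one-dimensional profile appears, and sub- and supersolutions are compared. Here the half-space is $\R^5_+$, and its vertical variable is the modulus of a quaternion. The $\alpha$-harmonic extension itself, with the energy identities of~\cite{BCP}, is used for Theorem~\ref{thm:local}.

The comparison step uses a nonlocal calibration, a notion due to Cabr\'e~\cite{Cabre} and Pagliari~\cite{Pagliari}, in the one-sided form used for the classical perimeter in~\cite{DPP}. The new ingredient is the choice of the calibration. It agrees at short range with the one given by the function $|x'|^4-|x''|^4$ of~\cite{DPP}, and it is modified on each sphere of a certain pencil in $\R^5_+$. On each of these spheres the nonlinear quantity to be estimated is bounded below by its linearization at the cone. We make no claim about $N\le7$, nor about the Simons cones in $\R^{2n}$ with $n\ge5$.

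The paper is organized as follows. Section~\ref{sect:prelim} contains the comparison lemma and the definition of the calibration. In Section~\ref{sect:half} we separate variables and study the linearized problem. Section~\ref{sect:nonlinear} treats the nonlinear problem and ends with the proof of Theorems~\ref{thm:main}, \ref{thm:remainder} and~\ref{thm:local}.

\section{The fractional perimeter in $\R^N$}\label{sect:prelim}

\subsection{Preliminaries}

The extension $w=\ext_\alpha(u)$ is the solution of $\operatorname{div}(y^{1-\alpha}\nabla w)=0$ in $\R^{N+1}_+$ with trace $u$ given by the Poisson kernel. Where $u$ is smooth it satisfies, see~\cite{CS},
\begin{equation}\label{eq:DN}
-\lim_{y\to0^+}y^{1-\alpha}\partial_yw=\kappa_\alpha(-\Delta)^{\alpha/2}u,\qquad\kappa_\alpha>0.
\end{equation}
Let $X^\alpha(\R^{N+1}_+)$ be the completion of $C_0^\infty(\overline{\R^{N+1}_+})$ for $\|\phi\|_{X^\alpha}^2=\int y^{1-\alpha}|\nabla\phi|^2$. By~\cite[Lemmas 2.2 and 2.3]{BCP},
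\begin{equation}\label{eq:energy}
\|\phi\|^2_{X^\alpha}=\kappa_\alpha\|\tr(\phi)\|^2_{\dot H^{\alpha/2}}+\|\phi-\ext_\alpha(\tr(\phi))\|^2_{X^\alpha}.
\end{equation}

We denote by
$$
\av f=\frac2\pi\int_{-1}^1f(s)\sqrt{1-s^2}\,ds
$$
the average over $S^3$ of a function of one coordinate. The Chebyshev polynomials of the second kind are orthonormal for this average. Their generating function gives, for $0\le p,q<1$,
\begin{equation}\label{eq:cheb}
\av{\frac{s+\tau}{(1+2ps+p^2)(1+2qs+q^2)}}=\frac{2\tau-p-q}{2(1-pq)},\qquad
\av{\frac{1-s^2}{1+2qs+q^2}}=\frac{3-q^2}4.
\end{equation}
We also use Euler's integral~\cite[Theorem 2.2.1]{AAR} in the form
\begin{equation}\label{eq:euler}
(1+X)^{-\alpha/2}=\int_0^1(1+bX)^{-j}\,d\nu_j(b),\qquad X>-1,\quad j=1,4.
\end{equation}
Here $\nu_j$ is the probability measure proportional to $b^{\alpha/2-1}(1-b)^{j-\alpha/2-1}db$. The mean of $\nu_1$ is $\alpha/2$.

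\subsection{A comparison lemma}

The following is a variant of the calibration argument in~\cite{Cabre,Pagliari}.

\begin{lemma}\label{lem:comparison}
Let $E\subset\R^N$ satisfy $P_\alpha(E;\Omega)<\infty$. Let $\zeta(x,z)\in[-1,1]$ be measurable and antisymmetric, with $\zeta(x,z)=1$ for a.e.\ $x\notin E$, $z\in E$. Let $\mathcal K_\delta(x,z)\ge0$ be symmetric kernels which increase a.e.\ to $|x-z|^{-N-\alpha}$ as $\delta\downarrow0$, and such that $\int\mathcal K_\delta(\cdot,z)\,dz\in L^1_{\rm loc}$. Assume that for all small $\delta$
$$
H_\delta(x)=\int\zeta(x,z)\mathcal K_\delta(x,z)\,dz
$$
satisfies $H_\delta\ge g$ a.e.\ in $E$ and $H_\delta\le-g$ a.e.\ in $E^c$, where $g\ge0$. Then
$$
P_\alpha(F;\Omega)-P_\alpha(E;\Omega)\ge\int_{F\triangle E}g\qquad\text{whenever }F\triangle E\subset\Omega.
$$
\end{lemma}

\demo We have $|\chi_F(z)-\chi_F(x)|\ge\zeta(x,z)(\chi_F(z)-\chi_F(x))$, with equality for $F=E$. Put $\varphi=\chi_F-\chi_E$, and let $P^\delta$ be the perimeter with kernel $\mathcal K_\delta$. All the integrals below converge absolutely, and
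$$
P^\delta(F;\Omega)-P^\delta(E;\Omega)\ge\frac12\iint\zeta(x,z)(\varphi(z)-\varphi(x))\mathcal K_\delta(x,z)\,dxdz=-\int\varphi H_\delta\ge\int_{F\triangle E}g.
$$
We conclude by monotone convergence.~\qed

\medskip
We now identify $\R^4$ with the quaternions and write $(x|z)=\overline{x'}z'+\overline{x''}z''$ for $x,z\in\R^8$. When $(x|z)\ne0$ we define $\ell\ge0$, $\tau$, $K$ and $\rho$ by
$$
\cosh\ell=\frac{|x|^2+|z|^2}{2|(x|z)|},\qquad\tau=\tanh\ell,\qquad K=\frac2{1+\tau^2},\qquad\rho=\frac{|z|^2-|x|^2}{|z|^2+|x|^2}.
$$
The first three are symmetric in $(x,z)$, and $\rho$ is antisymmetric. Since $|(x|z)|\le|x||z|$, we have $|\rho|\le\tau$, and therefore $|K\rho|\le\tanh2\ell<1$. Our calibration and kernels are
\begin{equation}\label{eq:zeta}
\zeta(x,z)=\sign\Big((1+K\rho)\frac{Q(z)}{|z|^2}-(1-K\rho)\frac{Q(x)}{|x|^2}\Big),\qquad
\mathcal K_\delta(x,z)=\frac{\chi_{\{\tau>\delta\}}}{|x-z|^{8+\alpha}}.
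\end{equation}
The function $\zeta$ is antisymmetric, and it equals $1$ if $x\notin\cO$ and $z\in\cO$. On $\{\tau>\delta\}$ we have $|x-z|^2\ge(1-\sqrt{1-\delta^2})(|x|^2+|z|^2)$, so $\int\mathcal K_\delta(x,z)\,dz\le C_\delta|x|^{-\alpha}$. It remains to estimate $H_\delta$.

\section{The problem in a half-space}\label{sect:half}

From now on we write $c=\sech\ell=\sqrt{1-\tau^2}$. We will often use
$$
\tau\le\ell,\qquad\tau c\le\tfrac12,\qquad\tau c^2<0.385.
$$

\subsection{Separation of variables}

For $0<\tau<1$ and $0<\gamma<1$ we define
\begin{equation}\label{eq:h}
h(s)=\frac{c^2(s+\tau)}{1+3\tau^2+\tau(3+\tau^2)s},\qquad
\psi(U)=\av{\sign\big(\gamma U+\sqrt{1-\gamma^2}\,s\big)},
\end{equation}
and
$$
I(\tau,\gamma)=\int_{-1}^1(1+\tau s)^{-\alpha/2}\,\psi\Big(\frac{s+h(s)}{\sqrt{1-s^2}}\Big)(1-s^2)\,ds.
$$
We also introduce the profile
$$
\Phi(\tau)={}_2F_1\Big(-\frac\alpha4,-\frac12-\frac\alpha4;2;1-\tau^2\Big).
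$$
The first two parameters lie in $(-1,0)$, so all the coefficients of this series are positive. The series converges at $\tau=0$. Thus $\Phi$ is positive, bounded and strictly decreasing on $[0,1]$.

\begin{lemma}\label{lem:separation}
Let $x\in\cO$, $x''\ne0$, and $\gamma=Q(x)/|x|^2$. Then, for a constant $C_\alpha>0$,
$$
H_\delta(x)=\frac{C_\alpha}{|x|^\alpha}\int_\delta^1\tau^{-1-\alpha}(1-\tau^2)^{\alpha/2-1}\,\Phi(\tau)\,I(\tau,\gamma)\,d\tau.
$$
\end{lemma}

\demo By homogeneity we may assume $|x'|=\cos\beta$ and $|x''|=\sin\beta$, so that $\gamma=\cos2\beta$. We use the orthogonal coordinates $(p,q)\in\R^4\times\R^4$ given by
$$
z'=\frac{x'}{|x'|}(p\cos\beta+q\sin\beta),\qquad z''=\frac{x''}{|x''|}(p\sin\beta-q\cos\beta).
$$
In these coordinates $x=(1,0)$, $(x|z)=p$, and
$$
Q(z)=\gamma(|p|^2-|q|^2)+2\sqrt{1-\gamma^2}\;p\cdot q.
$$
Put $\sigma=|p|$ and $r=|z|$. Then $r^2+1=2\sigma\cosh\ell$ and $|x-z|^2=2\sigma(\cosh\ell-\operatorname{Re}p/\sigma)$. For each direction $p/\sigma$ we rotate $q$ so that $p\cdot q=\sigma q_1$. After this, $\zeta$ depends only on $(\sigma,q)\in\R^5_+$. Integrating in $p/\sigma\in S^3$ we get
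\begin{equation}\label{eq:half}
H_\delta(x)=C_\alpha'\int_{\R^5_+\cap\{\tau>\delta\}}\zeta\,\sigma^{-1-\alpha/2}\av{(\cosh\ell-s)^{-4-\alpha/2}}\,d\sigma dq.
\end{equation}
We expand in powers of $s$, use $\av{s^{2j}}=(1/2)_j/(2)_j$, and apply Euler's transformation~\cite[Theorem 2.2.5]{AAR}. This gives
$$
\av{(\cosh\ell-s)^{-4-\alpha/2}}=c^{4+\alpha/2}\,{}_2F_1\Big(2+\frac\alpha4,\frac52+\frac\alpha4;2;c^2\Big)=c^{4+\alpha/2}\tau^{-5-\alpha}\Phi(\tau).
$$

The level sets of $\ell$ are the spheres $(\sigma-\cosh\ell)^2+|q|^2=\sinh^2\ell$. We parametrize them by
$$
\sigma=\cosh\ell+s\sinh\ell=\frac{1+\tau s}c,\qquad q=\sinh\ell\,\sqrt{1-s^2}\,\eta,\qquad|s|<1,\quad\eta\in S^3.
$$
Their normal velocity with respect to the parameter $\cosh\ell$ is $\sigma/\sinh\ell$. Hence
$$
d\sigma dq=\sigma\,\tau^4c^{-6}(1-s^2)\,d\tau\,ds\,d\eta.
$$
In these variables we also have
$$
\rho=\frac{\tau(s+\tau)}{1+\tau s},\qquad r^2=\frac{1+\rho}{1-\rho},\qquad\frac1\sigma=\frac{1-\rho}c,\qquad\sigma^2-|q|^2=1+2\sigma s\sinh\ell.
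$$
With $\lambda=(1-K\rho)/(1+K\rho)$, it follows that
$$
\frac{1-\lambda r^2}{2\sigma\sinh\ell}=\frac{(K-1)\rho}{\tau(1+K\rho)}=h(s).
$$
Therefore
$$
\zeta=\sign\big(Q(z)-\lambda r^2\gamma\big)=\sign\Big(\gamma(s+h(s))+\sqrt{1-\gamma^2}\sqrt{1-s^2}\,\eta_1\Big).
$$
We substitute in~\eqref{eq:half} and integrate in $\eta$.~\qed

\subsection{The linear problem}

The derivative of $I(\tau,\gamma)$ with respect to $\gamma$ at $\gamma=0$, that is, at the cone, is $2\Lambda(\tau)$, where
$$
\Lambda(\tau)=\av{(1+\tau s)^{-\alpha/2}(s+h(s))}.
$$

\begin{lemma}\label{lem:mean}
We have $\frac14\tau c^2\le\av h\le0.28\,\tau c^2$.
\end{lemma}

\demo Let $q=\tanh(3\ell/2)$. Since $\tanh3\ell=\tau(3+\tau^2)/(1+3\tau^2)$,
\begin{equation}\label{eq:hq}
h(s)=\frac{c^2(1+q^2)}{1+3\tau^2}\,\frac{s+\tau}{1+2qs+q^2}.
\end{equation}
Moreover, $q=\tau(4-c^2)/(4-3c^2+c^3)$ and $1+q^2=2(1+3\tau^2)/(4-3c^2+c^3)$. By~\eqref{eq:cheb},
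$$
\av h=\tau c^2\,\frac{4-5c^2+2c^3}{(4-3c^2+c^3)^2}
=\frac{\tau c^2}4\Big(1+\frac{c^2(1-c)}{(2-c)^2}\cdot\frac{2+3c-c^2}{2+3c-c^3}\Big).
$$
The last fraction lies in $(0,1]$. Since $c/(2-c)\le\exp(-2(1-c))$, the preceding one is at most $(1-c)\exp(-4(1-c))<0.1$.~\qed

\begin{lemma}\label{lem:linear}
We have $\Lambda(\tau)\ge\frac\tau4(1-\alpha-\tau^2)$.
\end{lemma}

\demo An integration by parts gives
$$
\av{(1+\tau s)^{-\alpha/2}s}=-\frac{\alpha\tau}6L(\tau),\qquad L(\tau)=\av{(1+\tau s)^{-1-\alpha/2}(1-s^2)}.
$$
The function $L$ is a power series in $\tau^2$ with nonnegative coefficients, and $L(0)=3/4$. The value $L(1)=\av{(1+s)^{-\alpha/2}(1-s)}$ is convex in $\alpha$. It equals $1$ for $\alpha=0$ and $16\sqrt2/(5\pi)<3/2$ for $\alpha=1$. Thus $L(\tau)\le\frac34(1+\tau^2)$, and
\begin{equation}\label{eq:loss}
\av{(1+\tau s)^{-\alpha/2}s}\ge-\frac{\alpha\tau}8(1+\tau^2).
\end{equation}

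Now let $0\le b\le1$ and $p_0=\tanh(\ell/2)$. Write $b\tau=2p/(1+p^2)$ with $0\le p\le p_0$. Then $p/p_0\le b$. With $q=\tanh(3\ell/2)$, the concavity of $\tanh$ on $(0,\infty)$ gives $2\tau-q\ge p_0$. By~\eqref{eq:hq} and~\eqref{eq:cheb},
$$
\av{\frac{h(s)}{1+b\tau s}}=\av h\,\frac{1+p^2}{1-pq}\Big(1-\frac p{2\tau-q}\Big)\ge(1-b)\av h.
$$
We integrate this against $\nu_1$ and use~\eqref{eq:euler} and Lemma~\ref{lem:mean}, obtaining
$$
\av{(1+\tau s)^{-\alpha/2}h(s)}\ge\frac{2-\alpha}8\,\tau(1-\tau^2).
$$
Adding~\eqref{eq:loss} completes the proof.~\qed

\section{The nonlinear problem}\label{sect:nonlinear}

The main step is to show that $I$ lies above its linearization.

\begin{prop}\label{prop:nonlinear}
For all $0<\tau<1$ and $0<\gamma<1$ we have $I(\tau,\gamma)\ge2\gamma\Lambda(\tau)$.
\end{prop}

We fix $\tau=\tanh\ell$ and divide the proof into several lemmas.

\subsection{A change of variables}

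Put $s=\tanh(t-\ell)$. Then $(1-s^2)\,ds=\sech^4(t-\ell)\,dt$, $\rho=\tau\tanh t$, and $h(s)=\sinh t/\cosh(t+2\ell)$. We introduce the constants
$$
A=\sinh4\ell=\frac{4\tau(1+\tau^2)}{c^4},\qquad B_0=\tau\cosh2\ell=\frac{c^2A}4,\qquad
D=A-B_0=\frac{\tau(1+\tau^2)(3+\tau^2)}{c^4}.
$$
The argument of $\psi$ in $I$ becomes
\begin{equation}\label{eq:T}
T(t):=\frac{s+h(s)}{\sqrt{1-s^2}}=\cosh\ell\,\frac{\sinh2t-B_0}{\cosh(t+2\ell)}
=\cosh\ell\,\Big(2\sinh(t-2\ell)+\frac D{\cosh(t+2\ell)}\Big).
\end{equation}
Since $2\cosh(t-2\ell)\cosh(t+2\ell)>\cosh4\ell>D$, the function $T$ is an increasing bijection of $\R$. It vanishes at the point $t_0\in(0,\ell)$ with $\sinh2t_0=B_0$. We have
$$
\tau=\sinh2\ell-B_0=2\cosh(\ell+t_0)\sinh(\ell-t_0),
$$
and therefore
\begin{equation}\label{eq:t0}
\ell-t_0\le\tau c/2\le1/4.
\end{equation}

We parametrize the pairs of points where $T$ takes opposite values by their midpoint $m\in(t_0,2\ell)$. Primes will denote derivatives with respect to $m$. Let
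$$
B=\sinh2m,\qquad P=\cosh^2(m+2\ell),\qquad\xi=\frac{B-B_0}{A-B},
$$
and define $v,U>0$ by
$$
\sinh^2v=P\xi,\qquad U^2=\frac A{B_0}(1+B^2)\,\xi.
$$
Both $v$ and $U$ increase from $0$ to $\infty$ as $m$ runs over $(t_0,2\ell)$.

\begin{lemma}\label{lem:pairs}
We have $T(m\pm v)=\pm U$. Moreover,
\begin{equation}\label{eq:varrho}
\varrho:=\frac{1+U^2}{\cosh^2v}=\frac B{B_0(1+\varepsilon)},\qquad
\varepsilon=\frac{\sinh^2(2\ell-m)}Z,\qquad Z=\frac D{B-B_0}+AB.
\end{equation}
The function $\varrho$ is nondecreasing in $m$, and $\varrho\ge1$.
\end{lemma}

\demo We have $A-B=2\cosh(m+2\ell)\sinh(2\ell-m)$ and
$$
\cosh(m+2\ell+v)\cosh(m+2\ell-v)=P+\sinh^2v=\frac{DP}{A-B}.
$$
Inserting this in the last expression in~\eqref{eq:T} gives
$$
\begin{aligned}
T(m\pm v)&=\pm2\cosh\ell\,\sinh v\,\big(\cosh(2\ell-m)-\sinh(2\ell-m)\tanh(m+2\ell)\big)\\
&=\pm\frac{2\cosh\ell\,\cosh2m\,\sinh v}{\cosh(m+2\ell)}=\pm U.
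\end{aligned}
$$
Next,
$$
1+U^2=\frac{B\,(D+AB(B-B_0))}{B_0(A-B)},\qquad\cosh^2v=\frac{D+(B-B_0)\sinh^2(m+2\ell)}{A-B}.
$$
Since $\sinh^2(m+2\ell)=AB+\sinh^2(2\ell-m)$, we obtain~\eqref{eq:varrho}.

We have $Z\ge D/(B-B_0)$ and $-Z'\le DB'/(B-B_0)^2$, and so $\varepsilon'\le\sinh^2(2\ell-m)B'/D$. On the other hand,
$$
B\sinh(2\ell-m)\le2\sinh m\sinh2\ell\le2\cosh(m+2\ell),
$$
which gives $B\sinh^2(2\ell-m)\le A-B\le D$. Hence $\varepsilon'\le B'/B$, and $\varrho'\ge0$. Finally, $\varrho\to1$ as $m\to t_0$.~\qed

\medskip
For $k\le\ell$ we set
$$
M(k)=\frac2\pi\int_\R T(t)\sech^4(t-k)\,dt.
$$

\begin{lemma}\label{lem:M}
If $t_0\le k\le\ell$, then $M(k)\le0.28\,\tau c^2-0.95\,(\ell-k)$.
\end{lemma}

\demo Put $r=k+2\ell$. We use~\eqref{eq:T}, the substitution $s=\tanh(t-k)$, and the second formula in~\eqref{eq:cheb} with $q=\tanh(r/2)$. This gives
$$
M(k)=\cosh\ell\,\Big(2\sinh(k-2\ell)+D\av{\frac{1-s^2}{\cosh r+s\sinh r}}\Big)=T(k)-\frac{D\cosh\ell}{\cosh r\,(1+\cosh r)^2}.
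$$
The term subtracted is decreasing in $k$. Hence $M(k)\le M(\ell)-(T(\ell)-T(k))$, where $M(\ell)=\av h\le0.28\,\tau c^2$ by Lemma~\ref{lem:mean}.

Let $a=\ell-k$, so that $a\le1/4$ by~\eqref{eq:t0}. The function $h$ is increasing, and $T(\ell)=h(0)\le\tau c^2$. Therefore $T(k)\le-\sinh a+h(0)\cosh a$, and
$$
T(\ell)-T(k)\ge\sinh a\,\big(1-h(0)\tanh(a/2)\big)\ge\Big(1-\frac{0.385}8\Big)a\ge0.95\,a.
$$
\qed

\subsection{Comparison with the linear problem}

Fix $k\le\ell$ and write $d=k-m$ and $\theta=\tanh^2v$. By Lemma~\ref{lem:pairs}, the difference between the two tails of $T$ at level $U$ is
$$
\mathcal T(U):=\int_{\{T>U\}}\sech^4(t-k)\,dt-\int_{\{T<-U\}}\sech^4(t-k)\,dt=\int_{v-d}^{v+d}\sech^4r\,dr.
$$
The addition formula for $\cosh$ then shows that
\begin{equation}\label{eq:R}
R(m):=(1+U^2)^2\,\mathcal T(U)=\varrho^2\,\Theta(d,\theta),
\end{equation}
where
$$
\Theta(d,\theta)=\int_0^d\sech^4r\;G(\theta\tanh^2r)\,dr,\qquad G(X)=\frac{2(1+6X+X^2)}{(1-X)^4}.
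$$
The function $\Theta$ is odd in $d$. For $d>0$ it is increasing in both variables.

\begin{lemma}\label{lem:crossing}
If $t_0<m<k$ and $R(m)\le2M(k)$, then $R'(m)<0$.
\end{lemma}

\demo By~\eqref{eq:t0} we have $0<d\le1/4$. Since $\sech^4r\ge1-2r^2$,
\begin{equation}\label{eq:Theta}
R\ge\Theta\ge2d\,(1-\tfrac23d^2)\ge2\cdot0.95\,d.
\end{equation}
The hypothesis and Lemma~\ref{lem:M} give $0.95\,(\ell-m)\le0.28\,\tau c^2$. Hence
\begin{equation}\label{eq:small}
d\le\ell-m\le0.3\,\tau c^2<0.116,\qquad0.7\,\ell\le m\le\ell.
\end{equation}
From~\eqref{eq:varrho} and~\eqref{eq:R},
\begin{equation}\label{eq:four}
d\,\frac{R'}R=4d\coth2m-\frac{2d\,\varepsilon'}{1+\varepsilon}+\frac{d\,\partial_\theta\Theta}\Theta\,\theta'-\frac{d\,\partial_d\Theta}\Theta.
\end{equation}
We estimate the four terms in turn.

(i) For $\lambda\ge1$ we have $\sinh\lambda\ell\ge\lambda\sinh\ell$ and $\cosh\lambda\ell\le(\cosh\ell)^{\lambda^2}$. With $\lambda=1.4$ this yields $\tanh2m\ge1.4\,\tau c$. Thus
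$$
4d\coth2m\le\tfrac67\,c\le\tfrac67\big(1-\tfrac12\tau^2\big).
$$

(ii) Since $m\le\ell$, we have $B-B_0\le\tau$. As $A\tau^2<D$, it follows that $Z'<0$. Hence
$$
-\varepsilon'\le2\varepsilon\coth(2\ell-m)\le2\varepsilon/\tau.
$$
Moreover, $Z\ge D/\tau\ge3/c^4$, and
$$
\sinh(2\ell-m)\le\sinh(1.3\,\ell)\le0.65\sinh2\ell=1.3\,\tau/c^2.
$$
So $\varepsilon\le0.57\,\tau^2$, and
$$
-\frac{2d\,\varepsilon'}{1+\varepsilon}\le0.684\,\tau^2c^2.
$$

(iii) For $0\le X\le d^2<0.0135$ we have
$$
\frac{dG}{dX}=\frac{4(5+10X+X^2)}{(1-X)^5}\le23,
$$
and so $\partial_\theta\Theta\le23\,d^3/3$. By~\eqref{eq:Theta} and~\eqref{eq:small}, $\Theta\ge1.98\,d$. Hence $0\le\partial_\theta\Theta/\Theta\le4d^2$. From $\theta=P\xi/(1+P\xi)$ and $P\ge1$ we get
$$
\theta'\le\frac{P\xi'}{(1+\xi)^2}+\frac{P'}{4P}\le\frac{PB'}D+\frac12\le\frac{2(1+3\tau^2)^2}{(3+\tau^2)\,\tau c^4}+\frac12.
$$
In the last step we used $P\le\cosh^23\ell=(1+3\tau^2)^2/c^6$ and $B'\le2(1+\tau^2)/c^2$. By convexity in $\tau^2$, we have $2(1+3\tau^2)^2/(3+\tau^2)\le(2+22\tau^2)/3$. Also $\tau c^4/2\le c^2/3$. Therefore $\theta'\le(1+7\tau^2)/(\tau c^4)$, and
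$$
\frac{d\,\partial_\theta\Theta}\Theta\,\theta'\le4d^3\theta'\le0.108\,\tau^2c^2(1+7\tau^2).
$$

(iv) Since $G$ is increasing, $\Theta\le d\,G(\theta\tanh^2d)$. Thus
$$
\frac{d\,\partial_d\Theta}\Theta\ge\sech^4d\ge1-2d^2>0.97.
$$

With $X=\tau^2\in(0,1)$, the first three terms in~\eqref{eq:four} add up to at most
$$
\tfrac67\big(1-\tfrac12X\big)+X(1-X)(0.792+0.756X)\le0.858+0.364X-0.756X^3<0.96.
$$
Hence $R'(m)<0$.~\qed

\begin{lemma}\label{lem:component}
For every $k\le\ell$ and $0<\gamma<1$,
$$
\int_\R\psi(T(t))\sech^4(t-k)\,dt\ge\frac{4\gamma}\pi\int_\R T(t)\sech^4(t-k)\,dt.
$$
\end{lemma}

\demo Let $J=2M(k)$. We claim that there is $m_*\in[t_0,2\ell]$ such that $R\ge J$ for $m<m_*$ and $R\le J$ for $m>m_*$.

For $m<k$ we have $R>0$. For $m\ge k$, the function $R=-\varrho^2\Theta(m-k,\theta)$ is nonpositive and nonincreasing, by Lemma~\ref{lem:pairs}. This proves the claim if $J\le0$. If $J>0$, Lemma~\ref{lem:crossing} shows that once $R\le J$, it stays so for all larger $m<k$. For $m\ge k$ we have $R\le0<J$. The claim follows.

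As a consequence, the function
$$
f(U)=\mathcal T(U)-J(1+U^2)^{-2}
$$
is nonnegative up to some $U_*\in[0,\infty]$ and nonpositive afterwards. We have $\int_0^\infty\mathcal T\,dU=\frac\pi2M(k)$ and $\int_0^\infty(1+U^2)^{-2}dU=\frac\pi4$, so $\int_0^\infty f=0$.

By~\eqref{eq:h}, $\psi$ is odd and
$$
\frac{d\psi}{dU}=\frac{4\mu}\pi(1-\mu^2U^2)_+^{1/2},\qquad\mu=\frac\gamma{\sqrt{1-\gamma^2}}.
$$
This derivative is nonincreasing for $U>0$, and hence $\int_0^\infty f\,d\psi\ge0$. The substitution $r=U/\sqrt{1+U^2}$ gives
$$
\int_0^\infty\frac{d\psi(U)}{(1+U^2)^2}=\frac{4\mu}\pi\int_0^1\big(1-(1+\mu^2)r^2\big)_+^{1/2}dr=\gamma.
$$
Therefore
$$
\int_\R\psi(T(t))\sech^4(t-k)\,dt=\int_0^\infty\mathcal T\,d\psi\ge\gamma J,
$$
which is the desired inequality.~\qed

\demodel{Proposition~{\rm\ref{prop:nonlinear}}} For $0<b<1$ define $a=a(b)>0$ by $\tanh a=b\tau$. By~\eqref{eq:euler} with $j=4$,
$$
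(1+\tau\tanh(t-\ell))^{-\alpha/2}\sech^4(t-\ell)=\int_0^1\cosh^4a\;\sech^4(t-\ell+a)\,d\nu_4(b).
$$
We apply Lemma~\ref{lem:component} with $k=\ell-a$, multiply by $\cosh^4a$, and integrate in $b$. Going back to the variable $s$, we obtain
$$
I(\tau,\gamma)\ge\frac{4\gamma}\pi\int_{-1}^1(1+\tau s)^{-\alpha/2}(s+h(s))\sqrt{1-s^2}\,ds=2\gamma\Lambda(\tau).
$$
\qed

\subsection{Proof of Theorems~\ref{thm:main}, \ref{thm:remainder} and~\ref{thm:local}}

The first theorem is a consequence of the second.

\demodel{Theorem~{\rm\ref{thm:remainder}}} Assume first that $N=8$. Let $x\in\cO$ with $x''\ne0$. The function $\Psi(\tau)=\tau^{1-\alpha}(1-\tau^2)^{\alpha/2}$ vanishes at $0$ and at $1$, and
$$
\frac{d\Psi}{d\tau}=\tau^{-\alpha}(1-\tau^2)^{\alpha/2-1}(1-\alpha-\tau^2).
$$
Lemma~\ref{lem:separation}, Proposition~\ref{prop:nonlinear} and Lemma~\ref{lem:linear} give
$$
H_\delta(x)\ge\frac{C_\alpha Q(x)}{2|x|^{2+\alpha}}\int_\delta^1\Phi\,d\Psi
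=\frac{C_\alpha Q(x)}{2|x|^{2+\alpha}}\Big(-\Phi(\delta)\Psi(\delta)-\int_\delta^1\Psi\,d\Phi\Big).
$$
Since $\Phi$ is bounded and strictly decreasing, the last bracket has a positive limit as $\delta\to0$. Thus, for all small $\delta$,
$$
H_\delta(x)\ge C\,\frac{Q(x)}{|x|^{2+\alpha}}\qquad\text{a.e.\ in }\cO,
$$
with $C>0$ independent of $\delta$ and $x$.

The reflection $x^*=(x'',x')$ preserves $(x|z)$ and changes the sign of $Q$. Hence $H_\delta(x^*)=-H_\delta(x)$. Also $P_\alpha(\cO;\Omega)<\infty$, because $\operatorname{dist}(\cdot,\partial\cO)^{-\alpha}$ is locally integrable. Lemma~\ref{lem:comparison} now applies with $g=C|Q(x)||x|^{-2-\alpha}$.

For $N>8$ we take $\zeta$ and the truncation $\{\tau>\delta\}$ in~\eqref{eq:zeta} independent of the last $N-8$ variables. Since
$$
\int_{\R^{N-8}}\big(|x-z|^2+|\tilde z|^2\big)^{-\frac{N+\alpha}2}d\tilde z=C(\alpha,N)\,|x-z|^{-8-\alpha},
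$$
the function $H_\delta$ only changes by a positive factor, and we conclude in the same way.~\qed

\demodel{Theorem~{\rm\ref{thm:local}}} Let $\varphi=\tr(\phi)$. Let $\mathcal B$ be the bilinear form of $\dot H^{\alpha/2}$, which is a positive multiple of
$$
\iint\frac{(f(x)-f(z))(g(x)-g(z))}{|x-z|^{N+\alpha}}\,dxdz.
$$
Take a ball $\Omega\subset\R^N$ containing the projection of the support of $\phi$, and $\eta\in C_0^\infty(\R^N)$ equal to $1$ near $\overline\Omega$. Write $u=u_1+u_2$ with $u_1=\eta u$. Then $u_1\in\dot H^{\alpha/2}$, since $\alpha<1$, and $u_2$ is bounded and vanishes near $\overline\Omega$. We have
$$
\int_{\R^{N+1}_+}y^{1-\alpha}\,\nabla\ext_\alpha(u_i)\cdot\nabla\phi=\kappa_\alpha\mathcal B(u_i,\varphi),\qquad i=1,2.
$$
For $i=1$ this follows by polarizing~\eqref{eq:energy}. For $i=2$ it follows by integrating by parts and using~\eqref{eq:DN}. Applying~\eqref{eq:energy} once more,
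$$
\int_{\R^{N+1}_+}y^{1-\alpha}\big(|\nabla(w+\phi)|^2-|\nabla w|^2\big)\ge\kappa_\alpha\big(\mathcal B(\varphi,\varphi)+2\mathcal B(u,\varphi)\big).
$$
Both $u$ and $u+\varphi$ take only the values $\pm1$. The right-hand side is therefore a fixed positive multiple of $P_\alpha(F;\Omega)-P_\alpha(\cO_N;\Omega)$, and Theorem~\ref{thm:remainder} concludes the proof.~\qed

\end{document}
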